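\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Form}{Form}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fH}{\mathfrak{H}}
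\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\rin}{\mathrm{in}}
\newcommand{\rout}{\mathrm{out}}

\title{Anti-Invariant Level-Rank Duality over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove level-rank duality for anti-invariant vector bundles, in all ranks and at all levels, over any locally noetherian base. The double cover may be \'etale, tamely ramified or wildly ramified, and no prime is excluded. The non-abelian theta functions on both sides form vector bundles compatible with base change, so their dimensions are the same as over the complex numbers.
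\end{abstract}

\maketitle

\section{Introduction}

Level-rank duality identifies the theta functions of level $k$ for vector bundles of rank $r$ on a curve with the dual of those of level $r$ for bundles of rank $k$. Over $\mathbb{C}$ it was proved at level one by Beauville, Narasimhan and Ramanan \cite{BNR}, and in general by Belkale \cite{Bel08,Bel09} and by Marian and Oprea \cite{MO}.

A double cover $p:X\to C$ with involution $\sigma$ leads to a twisted version of this statement, in which the Jacobian is replaced by the Prym variety, and vector bundles by anti-invariant ones, $\sigma^*E\cong E^\vee$. For complex \'etale covers Zelaci \cite{Zel} proved it at level one; theta functions of level one for ramified covers were studied by Mukhopadhyay and Zelaci \cite{MZ}. Baier, Bolognesi, Martens and Pauly \cite{BBMP} then constructed the Prym-Hitchin connection for \'etale covers, defined the duality map at all levels, and showed over $\mathbb{C}$ that it is flat. They expected it to be an isomorphism, and report in a footnote that Mukhopadhyay has since proved this in their setting.

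The purpose of this paper is to prove the duality with no condition on the base, the ramification or the genus. Let $\fS_r$ be the stack of hermitian bundles of rank $r$ with trivialised determinant, and $\fQ_k$ the stack of bundles of rank $k$ with a $K_C$-valued quadratic form compatible with the norm (Definition \ref{forms}). The latter carries a Pfaffian line bundle $\Pf$, and the canonical Pfaffian section of a tensor product gives a map
\[
SD:\ H^0(\fQ_k,\Pf^{\,r})^\vee\longrightarrow H^0(\fS_r,\cL_{r,k}),
\]
where $\cL_{r,k}$ is the theta bundle of level $k$. If $p$ is ramified one takes $k$ even, since $\fQ_k$ is otherwise empty. Our main result (Theorem \ref{main}) is that \emph{for every family of separable double covers of smooth projective curves over a locally noetherian scheme, both sides are vector bundles compatible with base change, and $SD$ is an isomorphism.} This includes families of mixed characteristic, and Artin--Schreier covers with arbitrary wild ramification. It follows that the twisted Verlinde numbers do not depend on the characteristic (Corollary \ref{verlinde}). We do not know of an earlier proof of the duality in any positive characteristic. The complex \'etale case is recovered along the way, and we claim no priority for it.

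The methods of \cite{Bel09,BBMP} depend on the complete reducibility of integrable modules, and on the fact that a flat morphism has constant rank. Both fail in positive characteristic. We show instead, directly, that every theta function in $E$ is a linear combination of the Pfaffians $\xi(E\otimes F)$. The tool is a complex of Clifford modules on the stack of \emph{all} vector bundles $F$ of a given rank and degree, which can be localised in two ways. Over the non-degenerate forms on $F$ it becomes the Pfaffian line bundle. Over the embeddings of $F^\vee$ in a fixed bundle it becomes the dual of the structure sheaf of an isotropic Quot scheme. The first description turns a linear relation between Pfaffians into the vanishing of a cohomology class. The second gives a residue map which turns this vanishing into the same relation for an arbitrary theta function.

Several ingredients have their origin elsewhere. Quot schemes entered the subject through \cite{Bel08,MO}. Our complex is a version of the spinor complex of Polishchuk and Vaintrob \cite{PV} in which the form may degenerate, and its two localisations are suggested by the two phases of a gauged linear sigma model, as in Hori's work \cite{Hori}. The vanishing of local cohomology by a weight estimate follows Teleman \cite{Tel} and Halpern-Leistner \cite{HL}. The passage between fixed and varying determinant uses the Fourier--Mukai transform in the manner of Pareschi \cite{Par} and Popa \cite{Popa}. We do not address higher cohomology, singular curves, or the connection itself in positive characteristic.

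Section \ref{background} introduces the two types of forms and the Pfaffian. Section \ref{geometry} establishes the facts about the moduli stacks that we need. In Section \ref{clifford} we construct the Clifford complex and study its first localisation, and in Section \ref{spanning} we use the second to prove the spanning theorem. The duality is deduced in Section \ref{duality}.

\section{Forms and Pfaffian line bundles}\label{background}

\subsection{Two types of forms}
A \emph{double cover} over a locally noetherian scheme $S$ is a finite flat morphism $p:X\to C$ of degree two between smooth projective $S$-curves with connected geometric fibres, which is separable on every fibre. We write $\sigma$ for its involution, $\bar a=\sigma^*a$, $\pi$ for any projection to the base, and $\lambda(V)=\det R\pi_*V$.

\begin{definition}\label{forms}
Let $V$ be a vector bundle on $X$. A \emph{hermitian form} on $V$ is a sesquilinear form $h$ on $p_*V$, with values in $p_*\cO_X$, such that $h(y,x)=\overline{h(x,y)}$. A \emph{quadratic form} on $V$ is an $\cO_C$-quadratic map $q:p_*V\to K_C$ such that $q(ax)=\Nm(a)q(x)$ for $a\in p_*\cO_X$. We call these two \emph{types} opposite to each other.
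\end{definition}

Put $V^\dagger=\sigma^*V^\vee$ in the hermitian case and $V^\dagger=\sigma^*V^\vee\otimes K_X$ in the quadratic case. A form induces a map $V\to V^\dagger$ (by duality for $p$ in the second case), and is \emph{non-degenerate} if this is an isomorphism. The slope of $V$ is then $0$, respectively $g_X-1$. We denote the stacks of non-degenerate hermitian and quadratic bundles of rank $r$ by $\fH_r$ and $\fQ_r$, and the fibre of $\det:\fH_r\to\fH_1$ over $\cO_X$ by $\fS_r$. If $p$ is \'etale or $2$ is invertible, a non-degenerate quadratic form is the same as a $\sigma$-symmetric isomorphism $\sigma^*V\cong V^\vee\otimes K_X$.

The forms of a given type on $V$ are the sections of a vector bundle $\Form(V)$ on $C$. For a line bundle it is $\Nm(V)^{-1}$, respectively $\Nm(V)^{-1}\otimes K_C$, and
\begin{equation}\label{sum}
\Form(V_1\oplus V_2)=\Form(V_1)\oplus p_*\mathcal{H}om(V_1,V_2^\dagger)\oplus\Form(V_2).
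\end{equation}
Hence $\chi(\Form(V))+\rk V\deg V$ depends only on the rank, the type and the genera. We write $H(A)=A\oplus A^\dagger$ for the hyperbolic bundle. An isotropic subbundle $W$ of a non-degenerate $V$ has a non-degenerate reduction $W^\perp/W$. Where $p$ is split, a bundle is a pair of modules and a form is a bilinear pairing between them. In particular, at an unramified point $x$ we can enlarge $V$ by length one and shrink it dually at $\sigma x$. We call this an \emph{elementary modification}.

There is a perfect $K_C$-valued pairing between hermitian forms on $F^\vee$ and quadratic forms on $F$, determined by $\langle y\otimes\bar y,q\rangle=q(y)$. Given a form on $V$, pulling it back along $x:F^\vee\to V$ defines a quadratic map
\begin{equation}\label{h}
h:\ p_*(F\otimes V)\longrightarrow\Form(F^\vee),\qquad h(ax)=\Nm(a)h(x).
\end{equation}
We write $h(x,y)=h(x+y)-h(x)-h(y)$ for its polar form. A form $q$ of the opposite type on $F$ now gives the $K_C$-valued quadratic form $\langle h(x),q\rangle$ on $p_*(F\otimes V)$. This construction is symmetric in $F$ and $V$, and the result is non-degenerate if both forms are.

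\subsection{The Pfaffian}
We recall the construction of the Pfaffian by spinors \cite{Mum71,LS,BD}, which does not require $2$ to be invertible. Let $G$ be a family of bundles of even rank on $C$ with a non-degenerate $K_C$-valued quadratic form. Locally on the base choose $G^+\supset G$ with $G^+/G$ finite and flat and $R^1\pi_*G^+=0$, and let $G^-\subset G$ be the dual lattice. The residue makes $L=\pi_*(G^+/G^-)$ a non-degenerate quadratic bundle, with Lagrangian subbundles $L_\rin=\pi_*(G/G^-)$ and $L_\rout=\pi_*G^+$. The spinor module $\bS=\Cl(L)/\Cl(L)L_\rin$ is locally free of rank one over $\Lambda L_\rout$. We put
\begin{equation}\label{pf}
\Pf(G)=\bS/L_\rout\bS\ \cong\ \bS^{L_\rout}\otimes(\det L_\rout)^{-1},
\end{equation}
where a superscript denotes the annihilated subspace. The vacuum vector $\vac\in\bS$ gives a section $\xi(G)$ of this line bundle, which is non-zero exactly where $H^0(G)=0$. Enlarging $G^+$ induces an isomorphism of these data, so they are globally defined. They are multiplicative in orthogonal sums, and $\mu_2$ acts on $\Pf(G)$ with weight $h^0(G)$ modulo $2$.

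For $E\in\fH_r$ and $F\in\fQ_k$ we write $\Pf(E\otimes F)$ and $\xi(E\otimes F)$, omitting $p_*$. When one factor, say $F$, is fixed, we write $\cP_F$ and $\xi_F$ for the resulting line bundle and section in the other variable.

\begin{lemma}\label{pflemma}\leavevmode
\begin{enumerate}[(a)]
\item For an isotropic subbundle $I\subset G$ there is a canonical isomorphism $\Pf(G)\cong\Pf(I^\perp/I)\otimes\lambda(I)^{-1}$. In particular $\Pf(G)^2\cong\lambda(G)^{-1}$.
\item If $F'$ is an elementary modification of $F$ at $x$, then $\cP_F\cong\cP_{F'}\otimes\det E_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $G^+=G(D)$ with $D$ large, and let $J=\pi_*(I(D)/I(-D))$. It meets the two Lagrangians in subbundles $J_\rin$ and $J_\rout$. Use a bar for the data of $I^\perp/I$, so that $\bar L=J^\perp/J$ and $\bS^J=\bar\bS\otimes\det(J/J_\rin)$. Multiplication by $\det(J/J_\rout)$ carries $\bS^{L_\rout}$ onto the line in $\bS^J$ annihilated by $\bar L_\rout$. Moreover $L_\rout$ is filtered with quotients $J_\rout$, $\bar L_\rout$ and $(J/J_\rout)^\vee$. By \eqref{pf} the two Pfaffians differ by $\det(J/J_\rin)\otimes(\det J_\rout)^{-1}=\lambda(I)^{-1}$. For the last claim take the diagonal in $(G,q)\oplus(G,-q)$.

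(b) The vector $\det(L'_\rin/L_\rin\cap L'_\rin)\cdot\vac$ is annihilated by $L_\rin'$, and identifies $\bS'\otimes\det E_x$ with $\bS$.
\end{proof}

\section{Geometry of the moduli stacks}\label{geometry}

Until Section \ref{families} we work over an algebraically closed field $\Bbbk$, of any characteristic. Our stacks are not quasi-compact. On an integral stack, however, $H^0$ of a line bundle is the intersection of its spaces of sections on dense quasi-compact open substacks. It therefore still commutes with field extensions and satisfies the K\"unneth formula when finite-dimensional.

\subsection{Smoothness and connected components}

\begin{lemma}\label{smooth}
The stack $\fX$ of non-degenerate bundles of a given type and rank is smooth. So is the stack of pairs $(V,W)$ with $V\in\fX$ and $W$ an isotropic subbundle, and its dimension is
\[
\dim\fX+\chi(W^\vee\otimes V)-\chi(W^\vee\otimes W)-\chi(\Form(W)).
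\]
The same holds relative to any base $S$.
\end{lemma}
\begin{proof}
Deformations of $(V,W)$ are governed by the complex
\[
p_*\mathcal{E}nd(V,W)\longrightarrow\ker\big(\Form(V)\to\Form(W)\big),
\]
whose first term consists of the endomorphisms preserving $W$. Where $p$ is split this map is surjective, by linear algebra. Its cokernel is thus a torsion sheaf, so the obstruction space $\bH^2$ vanishes. The dimension is minus the Euler characteristic. The case $W=0$ gives the first claim.
\end{proof}

By Tsen's theorem the norm $\Bbbk(X)^*\to\Bbbk(C)^*$ is surjective. Hence non-degenerate bundles of the same type and rank are generically isometric, and every such $E$ of rank at least two has an isotropic line subbundle $A^\dagger$. Put $E^\flat=(A^\dagger)^\perp/A^\dagger$. A splitting of the flag at the generic point makes $E$ and $H(A)\oplus E^\flat$ lattices in the same space. Let $g_t$ be the isometry of this space given by
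\begin{equation}\label{gt}
g_t=t^{-1}\text{ on }A,\qquad g_t=1\text{ on }E^\flat,\qquad g_t=t\text{ on }A^\dagger .
\end{equation}
By the Rees construction the lattices $g_tE$ extend to a family of non-degenerate bundles over $\mathbb{A}^1$, with special fibre $H(A)\oplus E^\flat$.

If $p$ is \'etale, tensoring with some $\kappa\in\fQ_1$ identifies $\fH_k$ with $\fQ_k$. If $p$ is ramified then $\fQ_1$ is empty, because the trace form is degenerate, and so $\fQ_k$ is empty for odd $k$. \emph{From now on ranks of quadratic bundles are even if $p$ is ramified.}

\begin{lemma}\label{components}
Every connected component of $\fH_r$ contains a bundle $\cO^{r-1}\oplus N$. The stack $\fH_r$ is connected if $p$ is ramified, and has two components otherwise. The stack $\fQ_k$ has two components, and an elementary modification exchanges them.
\end{lemma}
\begin{proof}
A hermitian line bundle is a self-dual lattice in $\Bbbk(X)$, so it has the form $N=\cO(D-\sigma D)$. Its component depends only on $\deg D$. It is trivial if $D$ is a fibre of $p$ or a ramification point. So $\fH_1$ has at most two components, and one if $p$ is ramified.

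If $D$ is effective and disjoint from $\sigma D$, then $\cO\oplus N$ contains an isotropic line subbundle $\cO(-\sigma D)$. Since $H(A)\cong H(A^\dagger)$, every hermitian hyperbolic plane is therefore connected to some $\cO\oplus N$. By degeneration and induction on $r$, every hermitian bundle is connected to some $\cO^{r-1}\oplus N$.

If $p$ is ramified, a quadratic bundle degenerates to some $H(A)$ with $\rk A=k/2$, whose component depends only on $\deg A$. For a line bundle $A$ and a point $y\in C$ outside the branch locus, $H(A)$ and $H(A\otimes p^*\cO(y))$ differ at $y$ by $\mathrm{diag}(z,z^{-1})\in \mathrm{SL}_2(\Bbbk((z)))$. This is a product of elementary matrices, so the two bundles are connected. Thus $\fQ_k$ has at most two components in all cases. Finally, an elementary modification changes the parity of $h^0$, by Lemma \ref{pflemma}(b).
\end{proof}

\subsection{Determinant maps}\label{dets}
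The stack $\fH_1$ is a $\mu_2$-gerbe over the kernel of $\Nm:J_X\to J_C$. This kernel is therefore smooth, and its identity component $P$ is an abelian variety, the Prym variety. The gerbe is trivial over $P$: the norm of a normalised Poincar\'e bundle is the pull-back of an element of $\Pic^0(P)$, which has a square root. We fix a section $P\to\fH_1$. It respects tensor products up to isomorphism, because a $\mu_2$-torsor on $P\times P$ that is trivial on both axes is trivial.

To each component $\fX$ of $\fH_r$ or $\fQ_k$ we attach a morphism $\alpha:\fX\to T$ to a torsor under an abelian variety, and an isogeny $f$ from $P$ to that abelian variety, such that
\[
\alpha(N\otimes V)=\alpha(V)+f(N).
\]
For $\fX\subset\fH_r$ we take for $\alpha$ the class of the determinant, with $T$ a component of $\ker\Nm$ and $f=r$. If $p$ is \'etale we do the same for $\fQ_k\cong\fH_k$. If $p$ is ramified and $\fX\subset\fQ_k$, we let $\alpha(F)$ be the class of the line bundle $\cP_F|_P$, which is ample by Lemma \ref{pflemma}(a). Then $T$ is a component of $\Pic(P)$, and $f$ is the polarisation defined by $\cP_F|_P$.

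Let $f,f'$ be the isogenies for $\fH_r$ and $\fQ_k$, and let $\chi_P$ be the Euler characteristic of the ample line bundle $N\mapsto\Pf(N\otimes E\otimes F)$ on $P$. The polarisation defined by this line bundle is $r$ times that of $\cP_F|_P$. Therefore
\begin{equation}\label{degrees}
\chi_P^2=\deg f\cdot\deg f'.
\end{equation}
In the \'etale case we use here that $\cP_\kappa$ is a principal polarisation \cite{Mum74}. This remains true in characteristic two, since $p$ and $P$ lift to characteristic zero.

\begin{lemma}\label{fibres}
The morphisms $\det:\fH_r\to\fH_1$ and $\alpha$ are flat, with integral fibres.
\end{lemma}
\begin{proof}
On each component the geometric fibres are isomorphic to one another, by the action of $P$. Source and target being smooth, the morphism is flat and the fibres are local complete intersections. It remains to show that the generic fibre, which is irreducible, is geometrically irreducible and generically smooth. For this it suffices to map a smooth stack $J$ to the source in such a way that the composite is smooth and surjective with connected fibres. Indeed, the generic fibre then has a geometrically connected subset in its smooth locus.

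For $\det$ we use the section $N\mapsto\cO^{r-1}\oplus N$. For $\fQ_k$ with $p$ ramified we use $A\mapsto H(A)\oplus F'$, with $F'$ fixed and $A$ in a component of $\Pic(X)$. By Lemma \ref{pflemma}(a) the composite is, up to sign and translation, the dual $J_X\to\widehat P$ of the closed embedding $P\subset J_X$. Its kernel is the abelian variety dual to $J_X/P$.
\end{proof}

\subsection{Families of extensions}
\begin{definition}
An \emph{extension family} of degree $\ell$ consists of an affine space $\bB$, on which $\Gm$ acts linearly with positive weights, and a family of non-degenerate bundles $(E_e)_{e\in\bB}$ with the following properties. The central fibre is $E_0=H(A)\oplus E^\flat$, with $A$ a line bundle of degree $\ell$. The $E_e$ are lattices in the generic fibre of $E_0$, all equal outside a finite set. Finally $E_{t\cdot e}=g_tE_e$, with $g_t$ as in \eqref{gt}.
\end{definition}

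Let $F$ be non-degenerate of the opposite type. By Lemma \ref{pflemma}(a), $g_t$ acts on $\Pf(E_0\otimes F)$ with weight
\[
n=\chi(A\otimes F).
\]
Thus a section of $\cP_F$ pulls back to $\bB$ as a polynomial of weighted degree $n$, well defined up to a scalar.

\begin{proposition}\label{dense}
Let $\fZ$ be a fibre of $\alpha$, in rank at least two. There are extension families of arbitrarily large degree whose image is dense in $\fZ$.
\end{proposition}
\begin{proof}
Let $U$ and $G$ be the unitary and special unitary groups of the generic fibre, over $K=\Bbbk(C)$. Say that two bundles are in the same \emph{class} if, as lattices, they differ by an adelic point of $G$. The group $G$ is quasi-split and simply connected, so each $G(K_y)$ is generated by points of unipotent radicals of parabolic subgroups \cite{St}. Each of these is joined to the identity by an affine line. In particular $\alpha$ is constant on classes.

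We first show that some class is dense in $\fZ$. Let $y$ be a branch point. A quadratic lattice at $y$ is hyperbolic. Indeed, a primitive isotropic vector $v$ has a dual partner $w$, and $w+av$ is isotropic for suitable $a$, by non-degeneracy. A hermitian lattice whose form on the fibre is not alternating has an orthogonal basis, and hence an orthonormal one, since every unit is a norm \cite[Chapter V]{Ser}. By Lemma \ref{components} this condition holds on a dense open substack. So the bundles in a dense open substack of $\fX$ are everywhere locally isometric, and differ by adelic points of $U$. The determinants of the local isometry group at $y$ include all $u/\bar u$ with $u$ a unit, and these have index at most two among the elements of norm one. Hence those bundles in our open substack which have a given determinant line bundle form finitely many classes. The determinants lie in a translate of $\ker\Nm$, so some class has closure of codimension at most $\dim P$. By Lemma \ref{fibres} it is dense in a fibre of $\alpha$, and after translation by $P$ it is dense in $\fZ$.

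Let $E$ be in this class. Choose a smooth affine group scheme $\mathcal{G}$ over $C$ with generic fibre $G$ acting on $E$, for instance a group smoothening \cite[\S7.1]{BLR} of the closure of $G$. The stack $\Bun_{\mathcal G}$ is smooth \cite[Proposition 1]{Hei}, and the image of its neutral component contains the class of $E$. Its cotangent space at the trivial torsor is $H=H^0(C,\mathrm{Lie}(\mathcal G)^\vee\otimes K_C)$.

An isotropic line $A^\dagger\subset E$ determines a parabolic subgroup of $G$, with unipotent radical $N$ and $\mathfrak n=\mathrm{Lie}\,N$. The variety of such lines has an affine space as a dense open subset. So we may prescribe the flags that the line induces at any finite set of unramified points. As $\mathfrak{sl}_{\rk E}$ is spanned by nilpotent elements of rank one, finitely many such conditions ensure that no non-zero element of $H$ annihilates $\mathfrak n$. Further general conditions force $\deg A$ to be as large as we like, because the lines with $\deg A$ bounded above form a bounded family.

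Choose an unramified point $y$ at which $E$ and $H(A)\oplus E^\flat$ agree. By Serre duality $\mathfrak n(K_y)$ surjects onto $H^\vee$. Let $\mathbb N\subset N(K_y)$ be the affine space of matrices whose off-diagonal entries are polar parts of order at most some large bound. Then $\mathbb N\to\Bun_{\mathcal G}$ is smooth at the identity, so $\mathbb N$ has dense image in $\fZ$. Take $\bB=\mathbb A^1\times\mathbb N$, attach to $(u,\nu)$ the lattice $g_uE$ modified by $\nu$ at $y$, and put $t\cdot(u,\nu)=(tu,g_t\nu g_t^{-1})$.
\end{proof}

It follows that $H^0(\fZ,\cP_F)$ is finite-dimensional and that regular functions on $\fZ$ are constant. Using the action of $P$, regular functions on $\fX$ are constant too. In rank one these statements are clear.

\subsection{Varying the determinant}

\begin{lemma}\label{seesaw}
For each component $\fX$ of $\fH_r$ there are line bundles $\cL$ on $\fX$ and $\cL'$ on $\fQ_k$ such that
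\[
\Pf(E\otimes F)\cong\Pf(\det E\otimes F)\otimes(\cL\boxtimes\cL')\qquad\text{on }\fX\times\fQ_k.
\]
\end{lemma}
\begin{proof}
We claim that the line bundle $\Pf(E\otimes F)\otimes\Pf(\det E\otimes F)^{-1}$ on $\fX$ does not depend on the geometric point $F$. For a line bundle $I$, the ratio $\lambda(E\otimes I)\otimes\lambda(\det E\otimes I)^{-1}$ is independent of $I$. So Lemma \ref{pflemma}(a) reduces the claim to $k\leq1$. Any two points of $\fQ_1$ are related by elementary modifications, and Lemma \ref{pflemma}(b) applies.

Now $\fX$ is smooth and connected, with only constant functions. Let $Y$ be a regular integral chart of $\fQ_k$. A line bundle on $\fX\times Y$ that is trivial on the geometric generic fibre over $Y$ is trivial on the generic fibre. It is therefore given by a divisor pulled back from $Y$, and is the pull-back of its direct image. The lemma follows.
\end{proof}

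Let $\fX$ and $\fX'$ be components of opposite types, in either order, and let $\fZ\subset\fX$ be a fibre of $\alpha$. Lemma \ref{seesaw} and the definition of $\alpha$ have three consequences. The Pfaffian of the tensor product is an exterior product on $\fZ\times\fX'$. For fixed $F\in\fX'$, the bundle $\Pf(N\otimes E\otimes F)$ is an exterior product on $P\times\fZ$. Finally, as $N$ runs through $P$, the bundles $\cP_{N\otimes F}\otimes\cP_F^{-1}$ run through $\alpha^*\Pic^0(T)$.

\begin{lemma}\label{fourier}
For $F\in\fX'$ we have
\[
h^0(\fX,\cP_F)=h^0(\fZ,\cP_F)\cdot\chi_P/\deg f .
\]
The space $H^0(\fZ,\cP_F)$ is spanned by the restrictions of the spaces $H^0(\fX,\cP_{N\otimes F})$, $N\in P$.
\end{lemma}
\begin{proof}
Take $\alpha(\fZ)$ as the origin of $T$, and put $\mathbb E=\alpha_*\cP_F$. The base change of $\fX$ along $f$ is $P\times\fZ$. Hence $f^*\mathbb E=H^0(\fZ,\cP_F)\otimes\Theta$, where $\Theta$ is ample with Euler characteristic $\chi_P$. The Fourier--Mukai transform exchanges $f^*$ with the direct image under the dual isogeny \cite[(3.4)]{Mukai}, whether or not $f$ is separable. So the transform of $\mathbb E$ is concentrated in degree zero, and no twist of $\mathbb E$ by $\Pic^0(T)$ has higher cohomology. This gives the formula. A linear form on the fibre $\mathbb E_0$ that annihilates the sections of all these twists is a morphism $\mathbb E\to\Bbbk(0)$ with zero transform. It vanishes, because the transform is an equivalence.
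\end{proof}

\section{The Clifford complex}\label{clifford}

In this section and the next, $V$ and $E$ are non-degenerate bundles of one fixed type, which may be either of the two. The letter $F$ denotes a vector bundle of rank $k$ whose slope $\mu$ is that of non-degenerate bundles of the opposite type. Let $\fY$ be the stack of pairs $(F,q)$, where $q$ is an \emph{arbitrary} form of the opposite type, and let $\fY^\circ\subset\fY$ be the non-degenerate locus.

\subsection{Definition}
Let $\fW$ be a quasi-compact open substack of the stack of bundles $F$. Choose a lattice $V^+\supset V$ and then a divisor $D$ on $C$, both sufficiently large. We obtain complexes of vector bundles on $\fW$,
\begin{align*}
M^0&=\pi_*(F\otimes V^+)\ \xrightarrow{\ \partial\ }\ M^1=\pi_*(F\otimes V^+/V),\\
B^0&=\pi_*\big(\Form(F^\vee)(D)\big)\ \xrightarrow{\ \partial\ }\ B^1=\pi_*\big(\Form(F^\vee)(D)|_D\big),
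\end{align*}
computing the cohomology of $F\otimes V$ and of $\Form(F^\vee)$. The map \eqref{h} gives a quadratic map $h:M^0\to B^0$. We also choose a bilinear map $\tilde h:M^0\times M^0\to B^0$ with $\tilde h(y,y)=h(y)$. For large $D$ one can take $\tilde h(y,y')=h(\vartheta y,y')$, where $\vartheta$ is a rational function on $X$ of trace one.

For a sufficiently small lattice $V^-\subset V$, the polar part of $h$ is a $B^1$-valued quadratic form on $L=\pi_*(F\otimes V^+/V^-)$, which vanishes on $L_\rin=\pi_*(F\otimes V/V^-)$. Let $\Cl(L)$ be its Clifford algebra over $\Sym B^1$, and put
\[
\bS_V=\Cl(L)/\Cl(L)L_\rin .
\]
This module does not depend on $V^-$, and is locally isomorphic to $\Lambda M^1\otimes\Sym B^1$. We write $\gamma$ for the Clifford action. Let $x$ be the tautological element of $M^{0\vee}\otimes M^0$, and let $\iota$ be the Koszul derivation of $\Lambda B^0\otimes\Sym B^1$ that extends $\partial$.

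\begin{definition}
The \emph{Clifford complex} of $V$ is
\[
\cC_V=\Sym M^{0\vee}\otimes\bS_V\otimes\Lambda B^0,\qquad d=\gamma(x)-h(x)\wedge{}+\iota .
\]
We put $\cK_V=\cC_V\otimes\det M^{0\vee}$.
\end{definition}

Here $L$ and $B^0$ are odd, and $d^2=\gamma(x)^2-\partial h(x)=0$. The construction works equally for families of bundles $V$. The scalar automorphisms of $F$ give a weight decomposition, and there are two gradings in which $d$ has degree one:
\[
\begin{array}{l|cccc|c}
 & M^{0\vee}&L&B^0&B^1&\text{a twisting line bundle}\\\hline
\text{weight}&-1&1&2&2&w\\
\text{first degree}&0&1&1&2&w\\
\text{second degree}&1&0&-1&0&0
\end{array}
\]
Only weight zero contributes to cohomology over $\fW$, and there the two gradings agree. With the first grading $\cC_V$ is a bounded below complex of vector bundles on the total space $\bM$ of $M^0$. With the second it is such a complex on the total space $\bY$ of $B^{1\vee}$. We may therefore compute $\bH^*(\fW,\cK_V)$ on either of these smooth stacks.

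\subsection{Cocycles}
For $y\in M^0$ put $\Gamma(y)=\gamma(y)-\tilde h(x,y)\wedge{}$, and let $\beta=\partial\tilde h$. Since $\Gamma(y)^2=\beta(y,y)$, these operators give an action of the Clifford algebra of $M^0$. The bilinear form $\beta$ identifies this algebra with the exterior algebra, compatibly with contractions \cite[\S9]{Bou}. We obtain operators $\Gamma(\omega)$ for $\omega\in\Lambda M^0$, characterised by $\Gamma(1)=1$ and
\[
\Gamma(y)\Gamma(\omega)=\Gamma\big(y\wedge\omega+\beta(y,\cdot)\lrcorner\,\omega\big).
\]
If $\beta(M',M'')=0$, then $\Gamma(\omega'\wedge\omega'')=\Gamma(\omega')\Gamma(\omega'')$ for $\omega'\in\Lambda M'$ and $\omega''\in\Lambda M''$.

We have $d=\Gamma(x)+\iota$ and $\iota\Gamma(y)+\Gamma(y)\iota=-\beta(x,y)$. Applying $d$ to $\Gamma(\omega)v$, the two contractions with $\beta(x,\cdot)$ cancel, and so
\begin{equation}\label{wick}
d\big(\Gamma(\omega)v\big)=\Gamma(x\wedge\omega)v\qquad\text{for }v\in\bS_V .
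\end{equation}
In particular $\mathsf N(v)=\Gamma(\det M^0)v$ is a cocycle in $\cK_V$. We call $\delta_V=\mathsf N(\vac)$ the \emph{vacuum cocycle}. It has weight and degree zero.

Suppose that $V=V_1\oplus H(A)$, with $A$ of any rank. We then take the lattices $V^\pm$ to be direct sums, indicate components by subscripts, and choose
\begin{equation}\label{adapted}
\tilde h(y,y')=\tilde h_{V_1}(y_1,y'_1)+h(y_A,y'_{A^\dagger}).
\end{equation}
The vector $\nu_A=\gamma(\det M^1_A)\vac$ of $\bS_{H(A)}$ is well defined and is annihilated by $L_A$.

\begin{lemma}\label{psi}
The formula $\Psi_A(z)=\Gamma(\det M^0_{A^\dagger})(z\otimes\nu_A)$ defines, with the usual signs, a chain map
\[
\Psi_A:\ \cK_{V_1}\otimes\lambda(F\otimes A)^{-1}\longrightarrow\cK_V .
\]
\end{lemma}
\begin{proof}
We have $d_V=d_{V_1}+\gamma(x_A)+\Gamma(x_{A^\dagger})$. The operators $\Gamma(y)$ with $y\in M^0_{A^\dagger}$ generate an exterior algebra, so the last term annihilates $\Psi_A(z)$. They anticommute with $d_{V_1}+\gamma(x_A)$, because the contributions $\pm\partial h(x_A,y)$ of $\gamma(x_A)$ and $\iota$ cancel. Finally $\gamma(x_A)\nu_A=0$.
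\end{proof}

\subsection{Restriction to non-degenerate forms}
We now use the second grading. By Serre duality, $\fY|_\fW$ is the zero scheme in $\bY$ of the section $q\mapsto q\circ\partial$ of $B^{0\vee}$, and $\iota$ is the Koszul differential of this section. Outside $\fY$ the complex $\cC_V$ is locally contractible, by exterior multiplication with a vector $b\in B^0$ such that $q(\partial b)=1$. So we can speak of its cohomology over an open substack of $\fY|_\fW$.

\begin{lemma}\label{nondeg}
Over $\fY^\circ$ the complex $\cK_V$ is quasi-isomorphic to $\Pf(V\otimes F)$, and $\delta_V$ corresponds to $\xi(V\otimes F)$. The map $\Psi_A$ induces an isomorphism of line bundles on $\fY^\circ$.
\end{lemma}
\begin{proof}
By Lemma \ref{smooth}, $\fY^\circ$ is smooth of codimension $\rk B^0$ in $\bY$, so the Koszul complex resolves its structure sheaf. Filter by the degree in $M^{0\vee}$; this filtration is finite in each cohomological degree. It follows that dividing by $\Lambda^{>0}B^0$ and the ideal of $\fY^\circ$ is a quasi-isomorphism onto $(\Sym M^{0\vee}\otimes\bS,\gamma(x))$. Here $\bS$ is the spinor module of $p_*(V\otimes F)$, which is locally free of rank one over $\Lambda M^0$. The only cohomology is therefore $\bS^{M^0}$, in degree zero, and the first two claims follow from \eqref{pf}. For the last, $\nu_A$ generates $\bS_{H(A)}$ freely over the exterior algebra of the Lagrangian defined by $A^\dagger$. This Lagrangian contains $M^0_{A^\dagger}$ as a subbundle, so $\gamma(\det M^0_{A^\dagger})\nu_A$ vanishes nowhere.
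\end{proof}

After a sufficiently positive twist, the degenerate forms can be ignored.

\begin{proposition}\label{vanishing}
Let $E^\flat$ be non-degenerate of rank $r-2\geq0$, and let $A$ be a line bundle whose degree exceeds a constant depending only on $r$, $k$ and the genera. For every $\fW$ there is a quasi-compact open $\fW^+\supset\fW$, independent of the auxiliary choices, with the following property. A class in $\bH^0(\fW^+,\cK_{E^\flat}\otimes\lambda(F\otimes A)^{-1})$ that vanishes over $\fY^\circ$ restricts to zero over $\fW$.
\end{proposition}
\begin{proof}
\emph{Step 1: the strata.} For $(F,q)\in\fY$ let $R$ be the kernel of $F\to F^\dagger$, and put $F_1=F/R$. Write $\rho=\rk R$ and $\deg R=\rho\mu+a$. The form descends to $F_1$, and $F_1\to F_1^\dagger$ is injective, so $a\geq0$. Under specialisation the flat limit of $R$ is a subsheaf of the new kernel. Hence $(\rho,a)$ can only increase in the lexicographic order, and it stays the same only if this limit is the whole kernel. The locus $\fY_{\leq(\rho,a)}$ is therefore open, and $\fY_{\leq(0,0)}=\fY^\circ$.

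Let $Z_0$ be the stack of triples $(R,F_1,q_1)$ with invariants $(\rho,a)$, where $q_1$ is generically non-degenerate. It is smooth, by the proof of Lemma \ref{smooth}. Let $Z\to Z_0$ be the smooth stack of extensions $0\to R\to F\to F_1\to0$. In any family parametrised by $Z$ the subbundle $R$ is the kernel of $F\to F^\dagger$, so $Z\to\fY_{\leq(\rho,a)}$ is a monomorphism. It is proper by the remark on flat limits. Thus it is a closed embedding.

\emph{Step 2: local cohomology.} Let $\rho>0$, and let $Z'\subset Z$ be the full preimage of a quasi-compact open $Z_0'\subset Z_0$. Form the complex over an open substack containing all bundles $F$ that occur in $Z'$. We claim that each term $\mathcal T$ of $\cK_{E^\flat}\otimes\lambda(F\otimes A)^{-1}$ has no cohomology with supports in the locally closed substack $Z'\subset\bY$.

Let $\mathcal N$ be the normal bundle of $Z'$ in $\bY$. The only non-zero local cohomology sheaf of $\mathcal T$ has an exhaustive filtration with quotients
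\begin{equation}\label{graded}
\mathcal T\otimes\det\mathcal N\otimes(\Sym^i\mathcal N^\vee)^\vee,\qquad i\geq0.
\end{equation}
At a split point $F=R\oplus F_1$, let $\Gm$ act with weight one on $R$ and trivially on $F_1$. Comparing tangent complexes gives an equality of virtual representations,
\[
\mathcal N=B^{1\vee}-R\Gamma(R^\vee\otimes F_1)+(\text{terms of weight }0).
\]
So the weights of $\mathcal N$ are at most zero, as are those of $M^{0\vee}$. The weights of $M^1$ and $B^0$ are at least zero. Hence the weights in \eqref{graded} are bounded above by the weight of
\[
\det\mathcal N\otimes\det B^0\otimes\det M^1\otimes\det M^{0\vee}\otimes\lambda(F\otimes A)^{-1}.
\]
By \eqref{sum}, this weight equals
\[
2\chi(\Form(R^\vee))+\chi\big(R\otimes(F_1^\vee)^\dagger\big)+\chi(R^\vee\otimes F_1)-\chi\big(R\otimes(E^\flat\oplus A)\big).
\]
Up to constants bounded in terms of $r$, $k$ and the genera, the four terms are
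\[
2\rho a,\qquad(k-2\rho)a,\qquad-ka,\qquad-(r-1)a-\rho\deg A .
\]
The first three cancel. So for large $\deg A$ all weights in \eqref{graded} are negative, on all strata at once.

The stack $Z'$ is a quotient $[K^1/K^0]$, where $K^0\to K^1$ is a complex of vector bundles of weight one on $Z_0'$ representing $R\pi_*(F_1^\vee\otimes R)$. We can compute cohomology with the \v Cech nerve $K^1\times(K^0)^j$, on which functions have weights at most zero. By the graded Nakayama lemma, the direct image of \eqref{graded} from each of these spaces to $Z'_0$ has only negative weights. As $\Gm$ acts by automorphisms of every object of $Z_0'$, such a sheaf has no cohomology. This proves the claim. Our complex is bounded below, so it too has no cohomology with supports in $Z'$.

\emph{Step 3: induction.} Put $O_1=\fY|_\fW$. Given a quasi-compact open $O_i\not\subset\fY^\circ$, let $Z$ be the largest stratum that meets it, and choose $Z'\supset O_i\cap Z$ as in Step 2. Choose a quasi-compact open $O_i'\subset\fY_{\leq(\rho,a)}$ containing $O_i$ with $O'_i\cap Z=Z'$, and put $O_{i+1}=O_i'\setminus Z'$. The pairs $(\rho,a)$ are well ordered, so after finitely many steps we arrive inside $\fY^\circ$. Let $\fW^+$ contain the images of all the $O'_i$. By Step 2, a class that vanishes over $O_{i+1}$ vanishes over $O_i'$, and hence over $O_i$.
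\end{proof}

\section{Pfaffians span the theta functions}\label{spanning}

\subsection{Statement and set-up}
The following is the central result of the paper.

\begin{theorem}\label{span}
Let $(E_e)_{e\in\bB}$ be an extension family of rank $r\geq2$, of either type, whose degree exceeds a constant depending only on $r$, $k$ and the genera. Let $F_0\in\fY^\circ$, and let $s$ be a section of $\cP_{F_0}$ on the stack of non-degenerate bundles of rank $r$. Then the polynomial $s|_\bB$ is a linear combination of the polynomials $\xi_F|_\bB$ with $F\in\fY^\circ$.
\end{theorem}

We make our choices in the following order. Write $E_0=H(A)\oplus E^\flat$ and $n=\chi(A\otimes F)$ as before, and put
\[
W_0=F_0^\vee,\qquad V_e=E_e\oplus H(W_0).
\]
Choose a lattice $V^\sharp$ containing all the $V_e$. Let $Q$ be the projective Quot scheme of its subsheaves $F^\vee$ with the rank and degree of $W_0$. Choose $\fW$ to contain all the bundles $F$ that occur in $Q$, and take $\fW^+$ from Proposition \ref{vanishing}. Finally choose the auxiliary data over $\fW^+$, with lattices $E^\pm$, $V^\pm$ that are twists of $E_0$, $V_0$ by divisors, and with $\tilde h$ as in \eqref{adapted}. Then $M^0$, $L$ and $\tilde h$ are independent of $e$. Only $L_\rin$ varies.

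\subsection{Degeneration of the vacuum cocycle}

\begin{lemma}\label{divisible}
Let $e\in\bB$. The vacuum cocycle of the family $(E_{t\cdot e})_{t\in\mathbb A^1}$ is $t^n\delta'$ for a cocycle $\delta'$. Moreover
\[
\delta'|_{t=0}=\Psi_A(\mathsf N(v_e))
\]
for a section $v_e$ of $\bS_{E^\flat}\otimes\lambda(F\otimes A)^{-1}$ over $\fW^+$.
\end{lemma}
\begin{proof}
Write $L_t$, $\bS_t$ and $\vac_t$ for the subbundle $L_\rin$, the module and the vacuum of $E_{t\cdot e}$. By \eqref{adapted} the vacuum cocycle factors as
\[
\Gamma(\det M^0_{A^\dagger})\,\Gamma(\det M^0_{E^\flat})\,\gamma(\det M^0_A)\vac_t .
\]
It suffices to show that $\gamma(\det M_A^0)\vac_t$ is divisible by $t^n$, and that at $t=0$ the quotient lies in the subbundle $\bS_{E^\flat}\otimes\nu_A$. The stack $\fW^+$ is smooth and irreducible, so we may check this on a chart of the dense open substack where $H^1(F\otimes A)=0$.

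The isometries $g_t$ act on $\Cl(L)$, trivially on $B^1$, and grade $L$ as $L^{-1}\oplus L^0\oplus L^1$ with $L^{-1}=L_A$. We have $L_t=g_tL_1$, and $L_0$ is the associated graded of $L_1$ for the filtration by the $L^{\geq j}$. Locally choose a graded complement $M$ of $L_0$ such that $M^0_A=H^0(F\otimes A)\oplus M^{-1}$. Then $M$ is a complement of every $L_t$, so the ordered monomials in a graded basis of $M$ give a basis of $\bS_t$ over $\Sym B^1$. Let $a_1,\dots,a_n$ be a basis of $H^0(F\otimes A)$. Our vector is $\gamma(\det M^{-1})\,a_1\cdots a_n\vac_t$.

Each $a_i$ lies in $L_0\cap L^{-1}$, hence in $L_1+L^{\geq0}$. The submodule of $\bS_1$ generated from $\vac_1$ by $L^{\geq0}$ and $B^1$ is stable under $L_1+L^{\geq0}$, and is spanned by the monomials in $M^{\geq0}$. Therefore
\[
a_1\cdots a_n\vac_1=(v_0+v_1+v_2+\cdots)\vac_1,
\]
where $v_j$ is a combination of such monomials on which $g_t$ has weight $j$. Applying $g_t$ gives
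\[
t^{-n}a_1\cdots a_n\vac_t=(v_0+tv_1+t^2v_2+\cdots)\vac_t .
\]
Since $v_0$ involves only $L^0=L_{E^\flat}$ and $B^1$, both claims follow.
\end{proof}

\subsection{A residue formula on the isotropic Quot scheme}

\begin{proposition}\label{residue}
For affine schemes $T$ of finite type over $\bB$ there are $\cO(T)$-linear maps
\[
\tau_T:\ \bH^0(\fW\times T,\cK_{E})\longrightarrow\cO(T),
\]
compatible with pull-back, such that $\tau_\bB(\delta_E)=s|_\bB$.
\end{proposition}
\begin{proof}
We use the first grading throughout.

\emph{Step 1: the universal isotropic Quot scheme.} Let $\mathfrak U$ be a quasi-compact open substack of the stack of non-degenerate bundles of rank $r+2k$ that contains all the $V_e$. Form $\cC_V$ over $\fW\times\mathfrak U$ using the lattice $V(D_1)$, with $D_1$ so large that $V_e(D_1)\supset V^+$ for all $e$. We take $D$ large enough for this lattice too. Let $\bM^\circ_{\mathfrak U}$ be the smooth open substack of $\bM$ on which $x:F^\vee\to V(D_1)$ is injective. Let $\fI\subset\bM_{\mathfrak U}^\circ$ be the zero scheme of
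\[
\zeta=(\partial x,-h(x))\in G:=M^1\oplus B^0 .
\]
It parametrises bundles $V$ with an isotropic subsheaf $W=F^\vee\subset V$.

Locally choose a $B^1$-valued bilinear form $b$ on $L$ which gives the quadratic form on the diagonal and satisfies $b(\cdot,L_\rin)=0$. It identifies $\cC_V$ with $\Lambda G\otimes\Sym B^1$. The differential becomes the sum of $\zeta\wedge{}$ and the contraction with
\[
\varphi=(b(x,\cdot),\partial):G\to B^1,\qquad\text{where }\varphi(\zeta)=0 .
\]
Outside $\fI$ this complex is locally contractible. At a point of $\fI$, the map $h(x,\cdot):p_*(F\otimes V)\to\Form(F^\vee)$ is generically surjective, because $x$ is injective and $V$ is non-degenerate. It is thus surjective on $H^1$, which says that $\varphi$ is surjective. Splitting off the Koszul complex $\Lambda B^1\otimes\Sym B^1$, we see that near this point $\cC_V$ is homotopy equivalent to $(\Lambda\ker\varphi,\zeta\wedge{})$.

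The expected dimension of the zero scheme of $\zeta\in\ker\varphi$ is the number in Lemma \ref{smooth}. It is attained on the smooth open substack $\fI^\circ$ where $W$ is saturated. This number drops by $r+k$ when $\deg W$ increases by one, while the subsheaves of colength $j$ in a bundle of rank $k$ depend on $jk$ parameters. Hence the locus where $W$ has colength $j$ in its saturation has dimension at most the expected one minus $jr$. It follows that $\zeta$ is a regular section of $\ker\varphi$, and that $\fI$ is a local complete intersection in which $\fI\setminus\fI^\circ$ has codimension at least $r\geq2$. In particular $\fI$ is normal, and $\cC_V$ is a perfect complex on $\bM_{\mathfrak U}^\circ$ with dual $\cO_\fI$.

\emph{Step 2: the section $s$.} By Lemma \ref{pflemma}(a), $s(W^\perp/W)$ is a section over $\fI^\circ$ of the line bundle
\[
\mathcal M=\Pf(V\otimes F_0)\otimes\lambda(F^\vee\otimes F_0).
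\]
By Step 1 it extends to $\fI$, and defines a morphism $\cC_V\to\mathcal M$ in the derived category of $\bM^\circ_{\mathfrak U}$. Pull this back to $\bB$, restrict to maps $x$ with values in $V^+$, and precompose with the inclusion of the Clifford complex formed with $V^+$. Trivialising $\Pf(V_e\otimes F_0)$ on $\bB$, we obtain
\[
\hat s:\ \cC_V\longrightarrow\lambda(F^\vee\otimes F_0)\qquad\text{on }\bM^\circ\times\bB .
\]
Here $\bM^\circ$ is the locus of injective maps $F^\vee\to V^+$ with $F\in\fW$. It is a smooth open subscheme of a Quot scheme of $V^+$, and it contains $Q$. Its dimension and canonical bundle are
\[
m=\rk M^0-\chi(F\otimes F^\vee),\qquad\omega=\det M^{0\vee}\otimes\lambda(F\otimes F^\vee).
\]

\emph{Step 3: definition of $\tau$.} Put $\epsilon=\det F\otimes\det F_0^{-1}$. For virtual bundles of rank zero, $\lambda$ of a tensor product is the Deligne pairing of the determinants \cite[\S7]{Del}. So, up to a constant line,
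\[
\lambda(F\otimes F^\vee)\otimes\lambda(F\otimes F_0^\vee)^{-1}\otimes\lambda(F^\vee\otimes F_0)^{-1}\cong\lambda(\epsilon)^{-1}\otimes\lambda(\epsilon^{-1})^{-1}.
\]
This is the pull-back of a line bundle of class $2\Theta$ on $J_X$. It has a section $\theta$ that does not vanish at $\epsilon=\cO$.

The line bundle $\mathcal D=\det M^{0\vee}\otimes\lambda(F\otimes W_0)$ has weight $-m$, and $\cC_V$ is acyclic outside $Q\times\bB$. Placing $\mathcal D$ in degree zero, we define $\tau_T$ as the composite
\begin{multline*}
\bH^0(\fW\times T,\cK_E)\xrightarrow{\ \Psi_{W_0}\ }\bH^m(\bM^\circ\times T,\cC_V\otimes\mathcal D)=\bH^m_{Q\times T}(\bM^\circ\times T,\cC_V\otimes\mathcal D)\\
\xrightarrow{\ \theta\hat s\ }H^m_Q(\bM^\circ,\omega)\otimes\cO(T)\longrightarrow\cO(T).
\end{multline*}
The last arrow is Grothendieck's trace, which exists because $Q$ is proper. Compatibility with pull-back is clear.

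\emph{Step 4: the value on the vacuum.} Write $M^0=M'\oplus M^0_{W_0}$, with $M'=M^0_E\oplus M^0_{W_0^\dagger}$. Let $\mathrm{Kos}$ be the Koszul complex, in degrees $0$ to $m$, of the section $(x',\partial x_{W_0})$ of the rank $m$ bundle $M'\oplus M^1_{W_0}$. By \eqref{wick} and \eqref{adapted}, the formula
\[
\omega'\otimes\eta\longmapsto\Gamma(\omega')\gamma(\eta)\vac,\qquad\omega'\in\Lambda M',\quad\eta\in\Lambda M^1_{W_0},
\]
defines a chain map $\mathrm{Kos}\to\cC_V$. It is the identity in degree zero, and sends the top class to $\pm\Psi_{W_0}(\delta_E)$.

The zero scheme of this section parametrises injections $F^\vee\to W_0$. These are isomorphisms, since the ranks and degrees agree. So it is the single reduced point $z=[W_0]$ of $\bM^\circ$, and $\mathrm{Kos}$ is dual to $\cO_z$. The composite of $\mathrm{Kos}\to\cC_V$ with $\hat s$ is given by the value of $s(W^\perp/W)$ at $W=W_0\subset V_e$, which is $s(E_e)$. The trace restricts to an isomorphism $\mathrm{Ext}^m(\cO_z,\omega)\to\Bbbk$, and $\theta(z)\neq0$. Thus $\tau_\bB(\delta_E)$ is $s|_\bB$ multiplied by a unit on $\bB$. This unit is a constant, and we divide $\tau$ by it.
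\end{proof}

\subsection{Proof of Theorem \ref{span}}
Let $e\in\bB$, and take $\delta'$ and $v_e$ from Lemma \ref{divisible}. The polynomials $s$ and $\xi_F$ are homogeneous of degree $n$. We apply Proposition \ref{residue} and Lemma \ref{nondeg} along $t\mapsto t\cdot e$, divide by $t^n$, and put $t=0$. This gives
\begin{equation}\label{cauchy}
\tau_{\{0\}}\big(\Psi_A\mathsf N(v_e)\big)=s(e),
\end{equation}
and shows that the value of $\Psi_A\mathsf N(v_e)$ at a point $F\in\fY^\circ$ is $\xi_F(e)\in\Pf(E_0\otimes F)$.

Suppose that $\sum_jc_j\xi_F(e_j)=0$ for all $F\in\fY^\circ$, and put $v=\sum_jc_jv_{e_j}$. The stack $\fY^\circ$ is reduced, and $\Psi_A$ induces an isomorphism over it. So the class of $\mathsf N(v)$ vanishes over $\fY^\circ$. By Proposition \ref{vanishing} it vanishes over $\fW$, and \eqref{cauchy} gives $\sum_jc_js(e_j)=0$.

Every linear form on the finite-dimensional space of polynomials of degree $n$ is a combination of evaluations. We have shown that any such form which annihilates all the $\xi_F$ annihilates $s$. \qed

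\section{Anti-invariant level-rank duality}\label{duality}

\subsection{The duality over a field}
The determinant may be fixed on either side, and the duality holds for each pair of components.

\begin{theorem}\label{field}
Let $\fX\subset\fH_r$ and $\fX'\subset\fQ_k$ be connected components, and let $\fZ\subset\fX$ and $\fZ'\subset\fX'$ be fibres of $\alpha$. For $E\in\fX$ and $F\in\fX'$, the section $\xi$ induces isomorphisms
\[
H^0(\fX',\cP_E)^\vee\cong H^0(\fZ,\cP_F)\ \ \text{if }E\in\fZ,\qquad
H^0(\fX,\cP_F)^\vee\cong H^0(\fZ',\cP_E)\ \ \text{if }F\in\fZ'.
\]
\end{theorem}
\begin{proof}
We first show that $H^0(\fZ,\cP_F)$ is spanned by the $\xi_{F'}$ with $F'\in\fX'$.

Let $r\geq2$. By Lemma \ref{fourier} we may assume, after moving $F$ in $\fX'$, that the given section $s$ extends to $\fX$. We extend it by zero to $\fH_r$. Let $\widetilde\fZ\to\fZ$ be the corresponding fibre of $\det:\fH_r\to\fH_1$. It is a $\mu_2$-torsor, and is integral by Lemma \ref{fibres}. On it all the $\cP_{F'}$ with $F'\in\fQ_k$ become isomorphic to $\cL$, by Lemma \ref{seesaw}. A family as in Proposition \ref{dense} lifts to $\widetilde\fZ$, and has dense image there. So by Theorem \ref{span}, $s$ is a linear combination of the $\xi_{F'}$ in $H^0(\widetilde\fZ,\cL)$. The weight of $\mu_2$ on $\Pf(\det E\otimes F')$ is different on the two components of $\fQ_k$. Hence these components contribute to different $\mu_2$-eigenspaces, and we can discard the terms with $F'\notin\fX'$.

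If $r=1$, then $\fZ=B\mu_2$. The space of sections is zero if $h^0(E\otimes F)$ is odd, and one-dimensional if it is even. In the even case we need an $F'$ with $h^0(E\otimes F')=0$. It exists, because a general elementary modification lowers a positive $h^0$ by one.

Similarly $H^0(\fZ',\cP_E)$ is spanned by the $\xi_{E'}$ with $E'\in\fX$. If $p$ is \'etale, this is the previous statement with the ranks exchanged. If $p$ is ramified, then $k\geq2$ and $\fX=\fH_r$, and it follows directly from Lemma \ref{fourier}, Proposition \ref{dense} and Theorem \ref{span}.

Both maps are therefore surjective. Take $E\in\fZ$ and $F\in\fZ'$. By Lemma \ref{fourier} and \eqref{degrees},
\[
h^0(\fZ,\cP_F)\leq h^0(\fX',\cP_E)=\frac{\chi_P}{\deg f'}\,h^0(\fZ',\cP_E)\leq\frac{\chi_P}{\deg f'}\,h^0(\fX,\cP_F)=h^0(\fZ,\cP_F).
\]
So both inequalities are equalities.
\end{proof}

\subsection{The duality over an arbitrary base}\label{families}
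We can now prove the main result.

\begin{theorem}\label{main}
Let $p:X\to C$ be a double cover over a locally noetherian scheme $S$. Let $r,k\geq1$, with $k$ even unless $p$ is \'etale. There is a line bundle $\cL_{r,k}$ on $\fS_r$ such that
\[
\Pf(E\otimes F)\cong\cL_{r,k}\boxtimes\Pf^{\,r}\qquad\text{on }\fS_r\times_S\fQ_k .
\]
The sheaves $\pi_*\cL_{r,k}$ and $\pi_*\Pf^{\,r}$ are locally free of finite rank, their formation commutes with base change to locally noetherian schemes, and $\xi$ induces an isomorphism
\[
SD:\ (\pi_*\Pf^{\,r})^\vee\xrightarrow{\ \sim\ }\pi_*\cL_{r,k}.
\]
\end{theorem}

\'Etale locally on $S$, the bundle $\cL_{r,k}$ is $\Pf(E\otimes\kappa)^k$ if $p$ is \'etale, and $\lambda(E)^{-k/2}$ if $k$ is even. This is seen by taking $F=\kappa^{\oplus k}$, respectively $F=H(\cO^{k/2})$.

\begin{proof}
The stack of double covers is smooth over $\mathbb Z$. Indeed $C$ is unobstructed, and the obstruction to lifting $p$ lies in $H^1$ of the torsion sheaf $\mathrm{coker}(T_X\to p^*T_C)$. As the assertion includes base change, we may assume that $S$ is connected and smooth over $\mathbb Z$.

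The neutral components of the fibres of $\fH_r$ form an open substack, smooth over $S$, which contains $\fS_r$. The proof of Lemma \ref{seesaw} applies to it unchanged. Restricting to $E=\cO^r$ identifies $\cL'$ with $\Pf^{\,r-1}$. With this rigidification the decomposition is unique, so it descends from charts. This gives $\cL_{r,k}$.

By Lemmas \ref{smooth} and \ref{fibres}, the stack $\fQ_k$ is smooth over $S$, and $\fS_r$ is flat with integral geometric fibres. On a geometric fibre $SD$ is an isomorphism. It is the sum of the first isomorphisms of Theorem \ref{field} over the two components of $\fQ_k$, whose targets are the two $\mu_2$-eigenspaces of $H^0(\fS_r,\cL_{r,k})$. Let $v(y)$ be the common dimension of the two sides at $y\in S$.

On an \'etale neighbourhood of $y$ we can choose sections $E_1,\dots,E_{v(y)}$ of the smooth locus of $\fS_r$, and $F_1,\dots,F_{v(y)}$ of $\fQ_k$, such that the matrix $\xi(E_i\otimes F_j)$ is invertible. Hence $v(\eta)\geq v(y)$, where $\eta$ is the generic point of $S$. For the converse, join $\eta$ to $y$ by a complete discrete valuation ring $R$. The module $H^0(\fQ_{k,R},\Pf^{\,r})$ is separated and torsion-free, and its reduction embeds in the space of sections on the special fibre. So it is free of rank at most $v(y)$. It spans the space of sections on the generic fibre, since a section has poles of finite order along the two components of the special fibre. Thus $v$ is constant.

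On our neighbourhood the $\xi_{F_j}$ are now a basis on every fibre, and a section on a fibre is determined by its values at the $E_i$. Let $T$ be locally noetherian over this neighbourhood, and let $u$ be a section of $\cL_{r,k}$ over $T$. After subtracting a unique $\cO(T)$-linear combination of the $\xi_{F_j}$, it vanishes at all the $E_i$. By flatness and induction on the length, it then vanishes over every artinian local $T$-scheme. So it is zero, by Krull's intersection theorem. Thus the $\xi_{F_j}$ are a basis of $\pi_*\cL_{r,k}$ after every base change. In the same way the $\xi_{E_i}$ are a basis of $\pi_*\Pf^{\,r}$, and the evaluations at the $F_j$ are a basis of its dual. The map $SD$ sends evaluation at $F_j$ to $\xi_{F_j}$.
\end{proof}

\subsection{Consequences}
Every double cover lifts to characteristic zero, by the smoothness used above. This gives

\begin{corollary}\label{verlinde}
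In every characteristic, and for any ramification, $h^0(\fS_r,\cL_{r,k})=h^0(\fQ_k,\Pf^{\,r})$ equals the corresponding number for a complex double cover with the same genera. Every theta function lifts along every lifting of the cover to a noetherian local ring.
\end{corollary}

\begin{remark}
Over $\mathbb C$ these spaces are compared with twisted conformal blocks in \cite{Zel,HK} and \cite[\S6]{BBMP}, and the dimensions of the latter are computed in \cite{DM}. For an \'etale cover of a curve of genus $g$ the resulting number is $\sum_\nu S_{0\nu}^{2-2g}$. The sum runs over the self-dual weights of $\mathfrak{sl}_r$ at level $k$, and $S_{0\nu}$ is an entry of the modular $S$-matrix.
\end{remark}

Finally we return to the setting of \cite{BBMP}, where $p$ is \'etale over a complex base and $g\geq2$. A non-semistable hermitian bundle has an isotropic subbundle of some rank $w$ and degree $d\geq1$. By Lemma \ref{smooth} such bundles have codimension at least $wd+w^2(g-1)\geq2$. The same estimate holds in $\fQ_k\cong\fH_k$, and in $\fS_r$ by the action of $P$. Our spaces of sections are therefore those on the moduli spaces of semistable bundles, and $SD$ is the map of \cite[\S7.1]{BBMP}. (For odd $r$ the odd component of $\fQ_k$ carries no sections, because $\mu_2$ acts non-trivially on $\Pf^{\,r}$.) That map is flat for the Prym-Hitchin connections by \cite[\S8]{BBMP}. It is thus an isomorphism of projectively flat bundles, and Theorem \ref{main} shows that it comes from an isomorphism of vector bundles over $\mathbb Z$.

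\begin{thebibliography}{99}

\bibitem{BBMP} T.~Baier, M.~Bolognesi, J.~Martens and C.~Pauly, \emph{The Prym-Hitchin connection and anti-invariant level-rank duality}, arXiv:2412.02895.

\bibitem{BNR} A.~Beauville, M.~S.~Narasimhan and S.~Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. \textbf{398} (1989).

\bibitem{BD} A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint, Chapter 4.

\bibitem{Bel08} P.~Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{Bel09} P.~Belkale, \emph{Strange duality and the Hitchin/WZW connection}, J. Differential Geom. \textbf{82} (2009).

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Bou} N.~Bourbaki, \emph{Alg\`ebre, Chapitre 9}, Hermann, 1959.

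\bibitem{Del} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987).

\bibitem{DM} T.~Deshpande and S.~Mukhopadhyay, \emph{Crossed modular categories and the Verlinde formula for twisted conformal blocks}, arXiv:1909.10799.

\bibitem{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{Hei} J.~Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. \textbf{347} (2010).

\bibitem{HK} J.~Hong and S.~Kumar, \emph{Conformal blocks for Galois covers of algebraic curves}, arXiv:1807.00118.

\bibitem{Hori} K.~Hori, \emph{Duality in two-dimensional $(2,2)$ supersymmetric non-Abelian gauge theories}, J. High Energy Phys. (2013), no.~10.

\bibitem{LS} Y.~Laszlo and C.~Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997).

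\bibitem{MO} A.~Marian and D.~Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. \textbf{168} (2007).

\bibitem{Mukai} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).

\bibitem{MZ} S.~Mukhopadhyay and H.~Zelaci, \emph{Conformal embedding and twisted theta functions at level one}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem{Mum71} D.~Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).

\bibitem{Mum74} D.~Mumford, \emph{Prym varieties I}, in Contributions to analysis, Academic Press, 1974.

\bibitem{Par} G.~Pareschi, \emph{Syzygies of abelian varieties}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Algebraic construction of Witten's top Chern class}, Contemp. Math. \textbf{276} (2001).

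\bibitem{Popa} M.~Popa, \emph{Verlinde bundles and generalized theta linear series}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{Ser} J.-P.~Serre, \emph{Local fields}, Springer, 1979.

\bibitem{St} R.~Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem{Tel} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000).

\bibitem{Zel} H.~Zelaci, \emph{Moduli spaces of anti-invariant vector bundles and twisted conformal blocks}, arXiv:1711.08296.

\end{thebibliography}

\end{document}
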